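# Minimum Spanning Tree Estimation in Insertion-Only and Random Order Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of estimating the weight of the minimum spanning tree (MST) of $n$ points that arrive in a stream. For high-dimensional Euclidean points, the best known one-pass approximation in polylogarithmic space is $\widetilde O(\log n)$, and the known constant-factor algorithms use $n^{\Omega(1)}$ space. We show that in insertion-only streams a constant-factor approximation needs only polylogarithmic space. The result holds for every arrival order and in every metric space. If the points arrive in random order, we obtain a $(1\pm\epsilon)$-approximation in one pass and polylogarithmic space, for every fixed $\epsilon>0$. In arbitrary order, this accuracy requires $\Omega(\sqrt n)$ bits.

## 1 Introduction

The weight of the minimum spanning tree is one of the basic statistics of a point set. It determines the cost of single-linkage clustering, and it approximates the optimal traveling salesman tour and Steiner tree within a factor of two. The tree itself is too large to keep in small memory, so a streaming algorithm is asked only for its weight.

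Indyk [Ind04] introduced this problem for points in $[\Delta]^d$ and gave an $O(d\log\Delta)$-approximation. Frahling, Indyk and Sohler [FIS05] obtained a $(1\pm\epsilon)$-approximation in space exponential in $d$. In high dimension, the ratio achievable in space $\mathrm{poly}(d,\log n\Delta)$ was improved to $O(\log^2 n)$ by Andoni, Indyk and Krauthgamer [AIK08], and to $\widetilde O(\log n)$ by Chen, Jayaram, Levi and Waingarten [CJLW22].

Chen, Cohen-Addad, Jayaram, Levi and Waingarten [CCJLW23] reached a constant ratio, namely $\widetilde O(\epsilon^{-2})$, in $n^{O(\epsilon)}$ space. They also showed that a one-pass $1.10$-approximation needs $\Omega(\sqrt n)$ space, and gave $(1\pm\epsilon)$-approximations with several passes and polynomial space. All of these algorithms allow deletions. To our knowledge, no better bounds were known without deletions, or even in random order.

This leaves a gap: *can one pass and polylogarithmic space give a constant-factor approximation in high dimension?* We answer the question for insertion-only streams. We also show that random order brings the constant down to $1+\epsilon$.

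### 1.1 Our Contribution

Let the nonzero distances lie in $[1,\Delta]$, and let $L=\lceil\log_2(n\Delta)\rceil$. Our algorithms only compute distances between stored points, so they work in any metric space.

- For arbitrary order, we give a one-pass $O(1)$-approximation that stores $L^{O(1)}$ points (Theorem 7). For $\ell_1$ or $\ell_2$ on $[\Delta]^d$, this is $d\cdot\mathrm{polylog}(nd\Delta)$ bits.
- For random order, we give a one-pass $(1\pm\epsilon)$-approximation that stores $O_\epsilon(1)\cdot L^{O(\epsilon^{-2}\log(1/\epsilon))}$ points (Theorem 10).

Proposition 14 confirms that the second guarantee is impossible in arbitrary order, even without deletions. We do not optimize the constant in the first result. The question for streams with deletions is not resolved here.

### 1.2 Our Techniques

We use two ideas from the frequency moment algorithm of Braverman, Viola, Woodruff and Yang [BVWY18]. The first, related to precision sampling [AKO11], is to multiply each item by a $p$-inverse random variable and attend only to items whose scaled value is large. The second is that, in random order, successive searches can run on short disjoint pieces of the stream.

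The MST weight is an integral, over thresholds $t$, of the number of components of the graph that joins points within distance $t$ [CRT05, CS09]. Let $r_i$ be the distance from the $i$-th point to the nearest *later* point. We scale $r_i$ by a $1$-inverse random variable and retain the point while its scaled value is at least about $t/L$.

The retained set is small, because $\sum_i r_i$ is the cost of the greedy online Steiner tree on the reversed stream [IW91]. It also covers all the points. It therefore replaces the quadtree used in earlier work. Discarding a sample when a later point supersedes it is familiar from distinct elements estimation [CVM22].

A sampled point can observe only the future. We therefore write the number of components as a telescoping sum, in which each point contributes one minus the number of later components that it touches. The point stores its neighborhood by brute force, and this identifies the components that it touches unless the neighborhood is too crowded.

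The main step is a packing bound: the errors caused by crowded neighborhoods, summed over *all* scales, are only a constant times the MST weight. A related case analysis between breadth-first search and neighborhood size appears, for Euclidean space, in [CCJLW23]. The bound is also in the spirit of the packing estimates for the analyst's traveling salesman problem [Jon90].

In random order, the packing bound shows that a crowded component matters only if it has a constant number of well-separated points. We explore such a component one step at a time, with a separate short window of the stream for each step. We then divide by the probability that the exploration succeeded, as Peng and Sohler [PS18] do for edge streams.

### 1.3 Roadmap

Section 2 contains definitions and a subsampling lemma. Section 3 proves the packing bound. Section 4 gives the algorithm for arbitrary order, and Section 5 gives the algorithm for random order. Section 6 contains the lower bound.

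## 2 Preliminaries

**Definition 1 (Point Stream)** *A point stream is a sequence $x_1,\dots,x_n$ of points of a metric space, possibly with repetitions, whose nonzero distances lie in $[1,\Delta]$. We write $P$ for the multiset of points and $w$ for its MST weight. The algorithm knows $n$ and $\Delta$, and can compute the distance between any two points that it holds.*

By increasing $\Delta$, we may assume that $L$ exceeds a large constant and that $1/\epsilon\le\Delta$. "With high probability" means with probability at least $1-(n\Delta)^{-3}$. In both algorithms, the memory other than stored points is $L^{O(1)}$ bits per stored point, for fixed $\epsilon$.

Balls $B(x,\rho)$ are closed. A set is *$s$-separated* if its pairwise distances exceed $s$. Let $G_t(Q)$ be the graph on $Q$ that joins points at distance at most $t$, and let $c(Q,t)$ be its number of components. We call $Q$ *$t$-connected* if $c(Q,t)=1$. By Kruskal's algorithm,
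$$w=\int_0^\infty \big(c(P,t)-1\big)\,dt. \tag{1}$$

For the analysis, embed $P$ isometrically in $\ell_\infty^n$ and draw the edges of an MST as segments. Let $\mu$ be the length measure of this tree, counted with multiplicity. Its total mass is $w$.

**Fact 2**

*(a) An $s$-separated subset of $P\cap B(y,\rho)$ has at most $1+2\mu(B(y,\rho+s/2))/s$ points. An $s$-separated subset of $P$ has at most $\max(1,2w/s)$ points.*

*(b) If $Q\subseteq P$ and every point of $P$ is within $s\le t/2$ of $Q$, then $c(P,t)\le c(Q,t)\le c(P,t-2s)$.*

For (a), if there are at least two points, their balls of radius $s/2$ are disjoint, and each contains tree length at least $s/2$. For (b), map every point to a nearest point of $Q$.

**Definition 3 (Heavy Set)** *Fix $K\ge1$ and a scale $t$. For a $t$-connected set $C\subseteq P$, let $D(C)=\mathrm{diam}(C)+t$. The set $C$ is* heavy *if $\mu(B(x,9D(C)))>Kt$ for some $x\in C$, and* light *otherwise.*

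Every $t$-connected superset of a heavy set is heavy.

The next lemma lets us describe an algorithm as if it could follow every point that is currently of interest.

**Lemma 4 (Subsampling)** *Suppose that points become* alive *on arrival and may later be killed. Each alive point runs a procedure on the subsequent stream, which detects its death and, if it survives, returns a value in $[-b,b]$, where $b\ge1$. Suppose that at most $N$ points are alive at any time, where $N$ is unknown. Let $\gamma\in(0,1)$ and $Z=\Theta(b^2L/\gamma^2)$.*

*There is an algorithm that runs $O(LZ)$ procedures at a time and, with high probability, estimates the sum of the returned values within $\gamma N$. The estimate is exact if $N\le Z$.*

The proof is in Section A.

## 3 A Packing Bound for Heavy Sets

By Fact 2, a $t$-separated set with at least two points has size at most $2w/t$. Summing this over all scales loses a factor of $L$, and for points on a line the loss is real. We show that it disappears for points whose surroundings contain much tree length.

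**Lemma 5** *Let $A\ge2$ and $K\ge1$. Consider $\ell$ scales, any two of which differ by a factor of at least $2$. For each scale $t$, let $S_t\subseteq P$ be a $t$-separated set such that $\mu(B(x,At))>Kt$ for all $x\in S_t$. Then*
$$\sum_t t\,|S_t|=O\!\left(\log A+\frac{A\ell}{K}\right)w.$$

**Proof** A scale with $|S_t|=1$ has $t<w$, so these scales contribute at most $2w$. Discard them. Define
$$H_t=\bigcup_{x\in S_t}B(x,t/2),\qquad U_t=\bigcup_{t'\le t/(16A)}H_{t'}.$$
Call $x\in S_t$ *fresh* if $\mu(B(x,t/4)\setminus U_t)\ge t/8$.

For fixed $t$, the sets $B(x,t/4)\setminus U_t$ are disjoint subsets of $H_t\setminus U_t$. If $t_0$ is the smallest scale for which a given point lies in $H_{t_0}$, then that point lies in $H_t\setminus U_t$ only when $t_0\le t<16At_0$. There are $O(\log A)$ such scales. Hence the fresh points contribute $O(\log A)\,w$.

Now suppose $x\in S_t$ is not fresh. Since $|S_t|\ge2$, the tree contains a path inside $B(x,t/4)$ from $x$ to the boundary of this ball. The function $f=\mathrm{dist}(x,\cdot)$ is $1$-Lipschitz and maps this path onto $[0,t/4]$. The part of the path outside $U_t$ has length less than $t/8$. So $f(B(x,t/4)\cap U_t)$ has Lebesgue measure at least $t/8$.

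The set $B(x,t/4)\cap U_t$ is covered by the balls $B(x',At')$ that meet $B(x,t/4)$, where $x'\in S_{t'}$ and $t'\le t/(16A)$. All these balls lie in $B(x,t/2)$. By the Vitali covering lemma, there is a disjoint subfamily whose threefold dilations cover the same set.

The image under $f$ of one dilation lies in an interval of length $6At'$. So the subfamily satisfies $\sum 6At'\ge t/8$, and
$$\mu(B(x,t/2))\ge K\sum t'\ge \frac{Kt}{48A}.$$
The balls $B(x,t/2)$ for $x\in S_t$ are disjoint. Thus the points that are not fresh contribute at most $48Aw/K$ at each scale. ∎

Write $\mathrm{sep}_s(C)$ for the largest size of an $s$-separated subset of $C$.

**Lemma 6** *Let $\epsilon\in(0,1]$ and $\alpha\ge1$. Consider $O(L/\epsilon)$ scales in geometric progression with ratio $1+\epsilon$. For each scale $t$, let $\mathcal F_t$ be a family of heavy $t$-connected sets, at pairwise distance more than $t$, each with $\mathrm{sep}_{\epsilon t}(C)\ge\alpha$. Then*
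$$\sum_t \epsilon t\,|\mathcal F_t|=O\!\left(\frac{\log(2\alpha/\epsilon)}{\epsilon\alpha}+\frac{L^2}{\epsilon^2K}\right)w.$$

**Proof** Let $\sigma=\epsilon t$. A largest $\sigma$-separated subset of $C$ covers $C$ within distance $\sigma$, and it is $(t+2\sigma)$-connected. Hence $D(C)\le4t\cdot\mathrm{sep}_\sigma(C)$.

For $0\le j\le L$, let $\mathcal F_{t,j}$ consist of the sets with $2^j\alpha\le\mathrm{sep}_\sigma(C)<2^{j+1}\alpha$. The union $S$ of their largest $\sigma$-separated subsets is $\sigma$-separated, and $|S|\ge2^j\alpha|\mathcal F_{t,j}|$. Every point $y$ of a heavy set $C$ has $\mu(B(y,10D(C)))>Kt$. So every $y\in S$ has $\mu(B(y,A\sigma))>K\sigma$, where $A=80\cdot2^j\alpha/\epsilon$.

Split the scales into $O(1/\epsilon)$ progressions with ratio at least $2$ and length $O(L)$. Lemma 5, applied to each of them, gives
$$\sum_t\sigma|\mathcal F_{t,j}|=O\!\left(\frac{j+\log(2\alpha/\epsilon)}{\epsilon\,2^j\alpha}+\frac{L}{\epsilon^2K}\right)w.$$
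Summing over $j$ proves the lemma. ∎

## 4 A Constant Approximation in Arbitrary Order

**Theorem 7 (Main Theorem)** *There is an absolute constant $C_0$ and a one-pass algorithm that, for every point stream in every order, stores $L^{O(1)}$ points and outputs $\widehat w$ with $w\le\widehat w\le C_0w$ with probability at least $0.99$.*

### 4.1 The Algorithm

We run the following procedure in parallel for the scales $t=\frac12,1,2,\dots,2^{\lceil\log_2\Delta\rceil}$. In this section $K=L^2$.

Each point $x_i$ receives an independent $1$-inverse random variable $X_i$. That is, $X_i$ is a positive integer with $\mathbb P[X_i\ge k]=1/k$. Let $\theta=t/(80L)$. All values of $X_i$ above $\theta$ have the same effect, so $O(L)$ bits suffice to store it.

The point $x_i$ is alive from its arrival until some later point $x_j$ satisfies
$$X_i\cdot\mathrm{dist}(x_i,x_j)\le\theta.$$
Let $R$ be the set of points alive at the end, and let $R_{>q}$ be the part of $R$ that arrives after $q$. Let $r_q$ be the distance from $q$ to the nearest later point, with $r_q=\infty$ for the last point.

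---

**Algorithm 1:** `Observe`$(q,t)$, run by an alive point $q$

**Initialize:** $M\leftarrow\Theta(L^4)$. Create an empty buffer for each radius $\rho=2t,4t,8t,\dots$, up to the first that exceeds $2(\Delta+2t)$.

**Update** $(x_j,X_j)$:
1. If $x_j$ kills $q$, stop. Otherwise update $r_q$.
2. Remove from every buffer the points that $x_j$ kills.
3. Add $(x_j,X_j)$ to every buffer with $\rho\ge\mathrm{dist}(q,x_j)$.
4. Permanently drop every buffer that holds more than $M$ points.

**Query:**
1. If no buffer remains, set $\widetilde k(q)=1$ if $r_q\le t/2$, and $\widetilde k(q)=0$ otherwise.
2. Otherwise, let $\rho$ be the largest remaining radius. Consider the components of $G_t$ on this buffer that have a point within $t$ of $q$. Call such a component *closed* if it lies in $B(q,\rho-t)$. Let $\widetilde k(q)$ be the number of closed ones, plus $1$ if any is not closed.
3. Return $1-\widetilde k(q)$.

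---

We estimate
$$Y_t=\sum_{q\in R}\big(1-\widetilde k(q)\big)$$
by Lemma 4, with $b=M$ and $\gamma=L^{-4}$. If the estimates are $\widehat Y_t$, the output is $\widehat w=4\sum_t t(\widehat Y_t-1)$.

### 4.2 The Scaled Set

**Lemma 8** *With high probability, the following hold at every scale $t$.*

*(a) Every $x_i$ is within $t/4$ of a point $x_j\in R$ with $j\ge i$.*

*(b) For every $q\in P$, every buffer radius $\rho$ and every time, the number of alive points in $B(q,\rho)$ is $O\big(L+L^2\mu(B(q,2\rho))/t\big)$.*

**Proof** For $0<r<\infty$ we have $\mathbb P[X_ir>\theta]=1/(\lfloor\theta/r\rfloor+1)$. This equals $1$ for $r>\theta$, and lies in $[r/(2\theta),r/\theta]$ for $r\le\theta$.

(a) Starting at $x_i$, repeatedly move to a nearest later point. Stop at the first point whose outgoing step would bring the total length above $t/4$. The last point of the stream has an outgoing step of length $\infty$, so we do stop. All visited points are within $t/4$ of $x_i$.

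The visited points belong to $R$ independently, and their outgoing steps have total length more than $t/4$. So the probability that none belongs to $R$ is at most $e^{-t/(8\theta)}=e^{-10L}$.

(b) Fix a time, and consider the points of $B(q,\rho)$ that have arrived. For each such $x_i$, let $r_i'$ be its distance to the nearest later point among them. If $x_i$ is alive, then $X_ir_i'>\theta$.

The points with $r_i'>s$ are $s$-separated, and this set is the same for all $s\in[0,1/2]$. Write $\mu'=\mu(B(q,2\rho))$. By Fact 2(a),
$$\sum_i\min(\theta,r_i')=\int_0^\theta|\{i:r_i'>s\}|\,ds\le\theta+\int_0^\theta\frac{2\mu'\,ds}{\max(s,1/2)}=\theta+O(L)\,\mu'.$$
The expected number of alive points is therefore at most $1+O(L^2)\mu'/t$. The $X_i$ are independent, so a Chernoff bound applies.

A union bound over scales, points, radii and times completes both parts. ∎

We condition on these events. We choose the constant in $M$ so that, by (b), the buffer of radius $\rho$ at $q$ is never dropped when $\mu(B(q,2\rho))\le Kt$.

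### 4.3 Counting Components From the Future

**Lemma 9** *We have $Y_t\ge c(R,t)$ at every scale, and $\sum_t t\,(Y_t-c(R,t))=O(w)$.*

**Proof** Fix $t$. Let $k(q)$ be the number of components of $G_t(R_{>q})$ that have a point within $t$ of $q$, and let $h(q)$ be the number of these that are heavy. Inserting the points of $R$ in reverse order shows that
$$c(R,t)=\sum_{q\in R}\big(1-k(q)\big).$$
Define
$$E_t=\{q\in R: r_q>t/2\ \text{ and }\ \mu(B(q,4t))>Kt\}.$$
We claim that
$$0\le k(q)-\widetilde k(q)\le(h(q)-1)_++\mathbb I[q\in E_t]. \tag{2}$$

Let $C$ be a light component counted by $k(q)$, and let $D=D(C)$. Choose a buffer radius $\rho_C\in[D+t,\,2(D+t))$. Then $C\subseteq B(q,\rho_C-t)$, and $B(q,2\rho_C)\subseteq B(x,9D)$ for $x\in C$. Since $C$ is light, the buffer of radius $\rho_C$ remains. There are now two cases.

*Some buffer remains.* The largest one holds exactly $R_{>q}\cap B(q,\rho)$. Its closed components are exactly the components counted by $k(q)$ that lie in $B(q,\rho-t)$. These include all the light ones. If $u\le h(q)$ components are left over, then $k(q)-\widetilde k(q)=(u-1)_+$.

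*No buffer remains.* Then $k(q)=h(q)$. The buffer of radius $2t$ was dropped, so $\mu(B(q,4t))>Kt$. If $r_q\le t/2$, Lemma 8(a) gives $k(q)\ge1$, and the difference in (2) is $h(q)-1\ge0$. Otherwise $q\in E_t$, and the difference is $h(q)$.

This proves (2). Next we follow the number of heavy components during the reverse insertion. If $h(q)\ge1$, this number decreases by $h(q)-1$. If $h(q)=0$, it either stays the same or increases by one. In the latter case we say that the component containing $q$ is *born*.

Let $\mathcal F_t$ be the family of born components, each taken at the moment of its birth. The number of heavy components starts at zero and is never negative, so
$$\sum_q(h(q)-1)_+\le|\mathcal F_t|.$$
When a component is born, each previously born set lies in a different component of the current graph. Hence the members of $\mathcal F_t$ are at pairwise distance more than $t$. Lemma 6, with $\epsilon=\alpha=1$ and $K=L^2$, gives $\sum_t t|\mathcal F_t|=O(w)$.

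Finally, $E_t$ is $(t/2)$-separated. Lemma 5, at the scales $t/2$ and with $A=8$, gives $\sum_t t|E_t|=O(w)$. Summing (2) completes the proof. ∎

**Proof** [of Theorem 7] Lemma 8(a) and Fact 2(b) give $c(P,t)\le c(R,t)\le c(P,t/2)$. The function $c(P,\cdot)$ is nonincreasing and is constant on $[0,1)$. So (1) gives
$$\sum_t t\,(c(P,t)-1)\ge w/2,\qquad \sum_t t\,(c(P,t/2)-1)\le4w.$$
By Lemma 9,
$$w/2\le\sum_t t\,(Y_t-1)\le O(w).$$

It remains to bound the sampling error. Once the $X_i$ are fixed, the alive points and their values are fixed. By Lemma 8(b) with the largest radius, at most $N=O(L+L^2w/t)$ points are alive at a time.

If $t>w$, then $N=O(L^2)\le Z$ and $\widehat Y_t=Y_t$. Otherwise, with high probability, $t|\widehat Y_t-Y_t|\le t\gamma N=O(w/L^2)$. The total error over all scales is $O(w/L)\le w/4$. Hence $w\le\widehat w\le O(w)$.

There are $O(L)$ scales, $L^{O(1)}$ running procedures per scale, and $O(LM)$ stored points per procedure. ∎

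## 5 A $(1\pm\epsilon)$ Approximation in Random Order

**Theorem 10** *Fix $\epsilon\in(0,1/10]$. There is a one-pass algorithm that, for every multiset $P$ presented in uniformly random order, outputs a number in $(1\pm\epsilon)w$ with probability at least $0.9$. It stores $O_\epsilon(1)\cdot L^{O(\epsilon^{-2}\log(1/\epsilon))}$ points.*

We prove an error bound of $O(\epsilon)w$. Rescaling $\epsilon$ then gives the theorem.

### 5.1 The Algorithm

The scales are $t=\epsilon(1+\epsilon)^j$ for $j\ge0$, up to the first that exceeds $\Delta$. At scale $t$, let $\sigma=\epsilon t$. The parameters are
$$\alpha=\lceil\epsilon^{-2}\log_2(1/\epsilon)\rceil,\qquad K=L^2/\epsilon^3,\qquad M=\lceil1+2K/\epsilon\rceil,\qquad\gamma=\frac{\epsilon^2}{\alpha L},$$
$$\delta=c_\epsilon L^{-4},\qquad\eta=(\alpha+1)\delta,\qquad b=\delta^{-\alpha-1},\qquad N_0=(M+\alpha)b/\gamma^2,$$
where $c_\epsilon>0$ is sufficiently small and depends only on $\epsilon$. Let $\pi(m)=1-(1-\delta)^m$.

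We may assume that the points have independent uniform arrival times in $[0,1]$. For $0\le i\le\alpha$, *window $i$* is the interval $[i\delta,(i+1)\delta)$. The *suffix* is $[\eta,1]$. The algorithm needs only the number of points in each window, and it draws these numbers from the multinomial distribution in advance.

A *greedy net* of a sequence assigns each point to the earliest existing center within distance $\sigma$. If there is none, the point becomes a new center. The centers are $\sigma$-separated.

A point arriving in window $0$ is alive until another point within distance $\sigma$ of it arrives in window $0$. Each alive point runs the following procedure.

---

**Algorithm 2:** `Explore`$(y_0,t)$, run by an alive point $y_0$

**Search:** Let $A_0=P\cap B(y_0,\sigma)$. For $i=1,\dots,\alpha$, let
$$A_i=\{z\in P:\ \sigma<\mathrm{dist}(z,\{y_0,\dots,y_{i-1}\})\le t\}.$$
Let $y_i$ be the first point of $A_i$ in window $i$. If there is none, end the search. Let $y_0,\dots,y_k$ be the points found.

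**Count:** The *visible* points are $y_0,\dots,y_k$, followed by the suffix. For $0\le i\le k$, let $\widehat m_i$ be the number of visible points in $A_i$.

**Test, if $k<\alpha$:** Reject if a visible point lies in $A_{k+1}$. Otherwise accept, and let $\widehat s$ be the number of visible points within $\sigma$ of $\{y_0,\dots,y_k\}$.

**Test, if $k=\alpha$:** For $\rho=t,2t,4t,\dots$, up to the first radius that is at least $\Delta+t$, maintain a greedy net of the visible points in $B(y_0,\rho)$, with a count for each center. Drop the net if it exceeds $M$ centers. Let $\Gamma_\rho$ be the component of $y_0$ in $G_t$ on the centers.

Accept if some remaining net has $\Gamma_\rho\subseteq B(y_0,\rho-t)$. For the smallest such $\rho$, let $\widehat s$ be the number of points assigned to $\Gamma_\rho$.

**Query:** Return $0$ on rejection. Otherwise return
$$\frac{\widehat m_0}{\widehat s\,\prod_{i=0}^k\pi(\widehat m_i)}.$$

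---

In both tests $\widehat m_0\le\widehat s$. Also $\widehat m_i\ge1$, so $\pi(\widehat m_i)\ge\delta$. The returned value therefore lies in $[0,b]$.

Let $Y(y)$ be the value returned by $y$, or $0$ if $y$ is not alive at the end of window $0$. We estimate $Y_t=\sum_{y\in P}Y(y)$ by Lemma 4, with parameters $b$ and $\gamma$. Call the estimate $\widehat Y_t$.

In parallel, we maintain a greedy net of the whole stream, and drop it if it exceeds $N_0$ centers. If this net remains, let $\widetilde c_t$ be the number of components of $G_t$ on its centers. Otherwise let $\widetilde c_t=\widehat Y_t$. The output is $\sum_t\sigma(\widetilde c_t-1)$.

The space bound in Theorem 10 follows from Lemma 4 and the choice of parameters.

### 5.2 The Expected Contribution of a Point

Fix $t$. Let $C(y)$ and $C^-(y)$ be the components of $y$ in $G_t(P)$ and $G_{t-4\sigma}(P)$, respectively. Call a component of $G_t(P)$ *good* if it is light or has $\mathrm{sep}_\sigma(C)\le\alpha$.

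A sequence $\mathbf y=(y_0,\dots,y_k)$ with $k\le\alpha$ is *admissible* if $y_i\in A_i$ for every $i$. It is *complete* if, in addition, $k=\alpha$ or $A_{k+1}=\emptyset$. Write $m_i=|A_i|$ and
$$\omega(\mathbf y)=\prod_{i=1}^k\frac1{m_i}.$$
This is the probability of $\mathbf y$ in an ideal search that draws each $y_i$ uniformly from $A_i$. For fixed $y_0$, the weights $\omega$ sum to $1$ over the complete sequences, and to at most $1$ over the admissible sequences of any given length.

Let $\mathcal D_{\mathbf y}$ be the event that $y_0$ survives window $0$ and its search begins with $\mathbf y$.

**Lemma 11** *For every admissible $\mathbf y$,*
$$(1-\eta)^\alpha\le\frac{\mathbb P[\mathcal D_{\mathbf y}]}{\prod_{i=0}^k\pi(m_i)/m_i}\le(1-\eta)^{-\alpha}.$$
*Conditioned on $\mathcal D_{\mathbf y}$ and on the arrival times of $y_0,\dots,y_k$, the other points arrive independently, and each misses the suffix with probability at most $\eta$.*

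**Proof** The point $y_0$ survives window $0$ with probability
$$\int_0^\delta(1-u)^{m_0-1}\,du=\frac{\pi(m_0)}{m_0}.$$

Condition on the search having found $y_0,\dots,y_{i-1}$, and on their arrival times. This only requires each other point to avoid a fixed subset of the earlier windows. The other points therefore remain independent. Each has a constant density in $[1,\kappa]$ on window $i$, where $\kappa=1/(1-\eta)$.

The set $A_i$ contains none of $y_0,\dots,y_{i-1}$. So the probability that $y_i$ is its first point in window $i$ is at most $\kappa\,\pi(m_i)/m_i$, and at least
$$\int_0^\delta(1-\kappa u)^{m_i-1}\,du\ge\frac{\pi(m_i)}{\kappa\, m_i}.$$
Multiplying these bounds proves the first statement. The second follows from the same description of the conditioning, since the avoided subsets are disjoint from the suffix. ∎

**Lemma 12** *For every $y\in P$,*
$$\mathbb E\,Y(y)\le\frac{1+O(\alpha\gamma)}{|C^-(y)|}+\frac{\gamma}{|P\cap B(y,\sigma)|}.$$
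*If $C(y)$ is good, then $\mathbb E\,Y(y)\ge(1-O(\alpha\gamma))/|C(y)|$, and $Y(y)$ depends only on the arrival times of the points of $C(y)$.*

**Proof** Let $y_0=y$. For each admissible $\mathbf y$, define the counts and the test as if the search had ended at $\mathbf y$. Set
$$V=\frac{\widehat m_0}{m_0}\prod_{i=0}^k\frac{\pi(m_i)}{\pi(\widehat m_i)},\qquad W=\prod_{i=0}^k\frac{m_i}{\widehat m_i}.$$
The function $\pi$ is increasing and concave, with $\pi(0)=0$. Hence $\widehat m_0/m_0\le V\le W$. On acceptance, we also have $V/\widehat s\le W/m_0$.

By Lemma 11 and $\eta\le\gamma$, the expected value returned for $\mathbf y$ is
$$(1\pm O(\alpha\gamma))\;\omega(\mathbf y)\;\mathbb E\big[\mathbb I[\text{accept}]\,V/\widehat s\;\big|\;\mathcal D_{\mathbf y}\big]. \tag{3}$$
The sum of (3) over all admissible sequences is an upper bound on $\mathbb E\,Y(y)$. The sum over the complete ones is a lower bound, because the search always ends at a complete sequence once it finds one.

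*Lower bound.* Let $C=C(y)$ be good and let $\mathbf y$ be complete. If $k<\alpha$, the test accepts because $A_{k+1}$ is empty.

If $k=\alpha$, then $C$ contains $\alpha+1$ points that are $\sigma$-separated, so $C$ is light. Take the radius $\rho^*\in[D(C),2D(C))$. By Fact 2(a), every net of radius at most $\rho^*$ has at most $1+2Kt/\sigma\le M$ centers, so it remains. Moreover $\Gamma_{\rho^*}\subseteq C\subseteq B(y,\rho^*-t)$. So the test accepts in this case too.

In both cases only points of $C$ are counted, so $\widehat s\le|C|$. Also $\mathbb E[V\mid\mathcal D_{\mathbf y}]\ge1-\eta$. Summing (3) over the complete sequences gives the lower bound.

Points outside $C$ are at distance more than $t$ from $C$. They could affect the outcome only by causing a net of radius at most $\rho^*$ to be dropped, which we have excluded. This proves the statement about dependence.

*Upper bound.* Write $C^-=C^-(y)$. Fix a chain $z_0=y,z_1,\dots$ in $C^-$, independently of the arrival times, as follows. Repeatedly add a point of $C^-$ whose distance to the chain lies in $(2\sigma,\,t-2\sigma]$. Stop when there is no such point, or when the chain has $M+1$ points.

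If the chain has at most $M$ points, then it covers $C^-$ within distance $2\sigma$. Otherwise, the first uncovered point on a path from $y$ in $G_{t-4\sigma}(P)$ could have been added.

Let $\mathcal B$ be the event that at least one of the following occurs:

1. More than a $\gamma$ fraction of one of the sets $A_0,\dots,A_k,C^-$ is not visible.
2. Some point of the chain is not visible.
3. The sequence $\mathbf y$ is not complete, and no point of $A_{k+1}$ is visible.

By Lemma 11 and Markov's inequality,
$$\mathbb P[\mathcal B\mid\mathcal D_{\mathbf y}]\le(\alpha+2)\eta/\gamma+(M+2)\eta=O_\epsilon(L^2\delta).$$

Suppose that $\mathcal B$ does not occur and the test accepts. Then $\mathbf y$ is complete. We claim that $\widehat s$ counts every visible point of $C^-$.

If $k<\alpha$, then $A_{k+1}=\emptyset$. The set of points within $\sigma$ of $\mathbf y$ therefore has no edge of length at most $t-\sigma$ to the rest of $P$. So it contains $C^-$.

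If $k=\alpha$, let $\Gamma=\Gamma_\rho$ be the accepted component. Any visible point within $t-\sigma$ of $\Gamma$ lies in $B(y,\rho)$ and is assigned to a center in $\Gamma$. By induction, this applies to every point of the chain. The chain is $2\sigma$-separated, so its points have distinct centers, and it has at most $M$ points. It therefore covers $C^-$. Every point of $C^-$ is then within $3\sigma\le t-\sigma$ of $\Gamma$, which proves the claim.

Outside $\mathcal B$, only complete sequences contribute, and they satisfy
$$V/\widehat s\le(1-\gamma)^{-\alpha-2}/|C^-|.$$
This gives the first term of the bound.

On $\mathcal B$ we use $V/\widehat s\le W/m_0$. We have $\widehat m_i\ge1$. Since $\eta\le1/16$, Lemma 11 gives
$$\mathbb P[\widehat m_i<m_i/2\mid\mathcal D_{\mathbf y}]\le2^{m_i}\eta^{m_i/2}\le2^{-m_i}.$$
So every moment of $m_i/\widehat m_i$ is bounded independently of $m_i$. Hölder's inequality gives $\mathbb E[W^2\mid\mathcal D_{\mathbf y}]=O_\epsilon(1)$. By Cauchy–Schwarz, the contribution of $\mathcal B$, summed over all admissible sequences, is $O_\epsilon(L\sqrt\delta)/m_0$. This is at most $\gamma/m_0$ when $c_\epsilon$ is small enough. ∎

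### 5.3 Combining the Scales

Let $g_t$ be the number of good components, and let $c_t^-=c(P,t-4\sigma)$. Call the scale $t$ *fine* if $N:=2w/\sigma\ge N_0$.

**Lemma 13** *At every fine scale, $\mathbb E|Y_t-g_t|\le c_t^--g_t+O(\alpha\gamma)N$.*

**Proof** Every $\sigma$-separated set has at most $N$ points, so $g_t\le c_t^-\le N$. Also
$$\sum_{y\in P}\frac1{|P\cap B(y,\sigma)|}\le N.$$
Indeed, the left side is the expected number of points that come last in their own $\sigma$-ball under a random order, and these points are $\sigma$-separated.

Write $Y_t=Y'+Y''$, where $Y'$ is the contribution of the good components. Lemma 12 gives
$$\mathbb E\,Y'\ge g_t-O(\alpha\gamma)N,\qquad \mathbb E\,Y'+\mathbb E\,Y''\le c_t^-+O(\alpha\gamma)N.$$
Since $Y''\ge0$, it follows that
$$|\mathbb E\,Y'-g_t|+\mathbb E\,Y''\le c_t^--g_t+O(\alpha\gamma)N.$$

By Lemma 12, different good components contribute independently. The alive points are $\sigma$-separated, so a good component contains at most $M+\alpha$ of them. Here we use Fact 2(a) for the light components. Each good component therefore contributes at most $(M+\alpha)b$, and
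$$\mathrm{Var}(Y')\le(M+\alpha)b\cdot\mathbb E\,Y'=O(\gamma^2N_0N)=O(\gamma^2N^2).$$
The lemma follows from the triangle inequality. ∎

**Proof** [of Theorem 10] The part of the integral (1) over $[0,\epsilon]$ is at most $\epsilon w$. Comparing the rest with Riemann sums gives
$$(1-\epsilon)w\le\sum_t\sigma\,(c(P,t)-1)\le\sum_t\sigma\,(c_t^--1)\le\frac{1+\epsilon}{1-4\epsilon}\,w. \tag{4}$$
A component that is not good is heavy and has $\mathrm{sep}_\sigma(C)>\alpha$. Lemma 6 therefore gives $\sum_t\sigma(c(P,t)-g_t)=O(\epsilon)w$. Together with (4),
$$\sum_t\sigma\,(c_t^--g_t)=O(\epsilon)\,w. \tag{5}$$

If the global net remains at scale $t$, then $\widetilde c_t\in[g_t,c_t^-]$ by Fact 2(b). If it is dropped, the scale is fine by Fact 2(a). At a fine scale at most $N$ points are alive at a time, so Lemma 4 gives $|\widehat Y_t-Y_t|\le\gamma N$ with high probability. On these events,
$$\sum_t\sigma\,|\widetilde c_t-c(P,t)|\le\sum_t\sigma\,(c_t^--g_t)+\sum_{t\text{ fine}}\sigma\big(|Y_t-g_t|+\gamma N\big).$$

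There are $O(L/\epsilon)$ scales, and $\sigma N=2w$. By (5) and Lemma 13, the right side has expectation
$$O(\epsilon)\,w+O(\alpha\gamma L/\epsilon)\,w=O(\epsilon)\,w.$$
Markov's inequality and (4) complete the proof. ∎

## 6 A Lower Bound for Arbitrary Order

For completeness, we give a short insertion-only version of the kind of lower bound proved in [CCJLW23].

We use the Boolean Hidden Matching problem. Alice has $x\in\{0,1\}^m$, where $4\mid m$. Bob has a perfect matching on $[m]$ and a bit $\beta_{uv}$ for each edge. They are promised that $x_u\oplus x_v\oplus\beta_{uv}$ has the same value on all edges, and Bob must find this value. A one-way protocol with success probability $3/4$ needs $\Omega(\sqrt m)$ bits [GKKRW07, VY11].

**Proposition 14** *A one-pass algorithm that approximates $w$ within a factor smaller than $7/6$, with probability at least $3/4$, on insertion-only streams in arbitrary order, needs $\Omega(\sqrt n)$ bits. This holds for points of $\ell_1$ that have $O(\log n)$-bit descriptions.*

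**Proof** Use unit vectors indexed by $[m]\times\{0,1\}$. Alice inserts $e_{u,x_u}$ for every $u$ and sends the memory state. For each edge $uv$, Bob inserts
$$e_{u,0}+e_{v,\beta_{uv}}\qquad\text{and}\qquad e_{u,1}+e_{v,1-\beta_{uv}}.$$
Two points of Alice are at distance $2$, and two points of Bob are at distance $4$. A point of Alice and a point of Bob are at distance $1$ if they share a coordinate, and $3$ otherwise.

If the common value is $0$, the two points of Alice for each edge are adjacent to the same point of Bob. Then $w=m+2(m/2-1)+3m/2=3.5m-2$. If it is $1$, they are adjacent to different points of Bob, and $w=m+2(m-1)=3m-2$. The ratio exceeds $7/6$, and $n=2m$. ∎

## A Proofs

**Proof** [of Lemma 4] We may assume $N\le n$. For each rate $p=1,\frac12,\dots,2^{-\lceil\log_2 n\rceil}$, follow each alive point independently with probability $p$, and discard it when it is killed. Abandon a rate if it ever follows more than $2Z$ points at once. At the end, take the largest remaining rate $p$ and output $1/p$ times the sum of its values.

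Let $p^*$ be the largest rate with $p^*N\le Z$. If $p^*=1$, this rate is never abandoned and the output is exact.

Otherwise $p^*N>Z/2$. By a Chernoff bound and a union bound over the $n$ times, the rate $p^*$ is abandoned with probability at most $ne^{-Z/3}$.

For each $p\ge p^*$, consider the estimate that this rate would produce if it were never abandoned. It is unbiased, and it is a sum of at most $N$ independent terms, each bounded by $b/p$ and of variance at most $b^2/p$. By Bernstein's inequality, its error exceeds $\gamma N$ with probability at most
$$2\exp\!\big(-\Omega(\gamma^2pN/b^2)\big)\le2\exp\!\big(-\Omega(\gamma^2Z/b^2)\big).$$
A union bound over the rates proves the lemma, provided the constant in $Z$ is large enough. ∎
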